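# Pólya urns follow Lebesgue-typical orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a transfer principle for stochastic approximation with step $1/n$ and nondegenerate noise. An asymptotic behaviour has positive probability if and only if the mean ODE exhibits it on a set of initial points of positive Lebesgue measure. This holds within a class of *tame* trajectories, which includes all convergent ones, all Lyapunov regular ones, and all those attracted to a periodic orbit or a hyperbolic set. It can fail outside this class. For irreducible multi-drawing Pólya urns, balanced or not, we determine exactly the null sets of the law of the limit. When the mean field is hyperbolic, the urn almost surely selects an attractor and equidistributes according to its Sinai–Ruelle–Bowen measure. Finally, almost sure convergence of a multi-drawing urn is undecidable.

## 1. Introduction

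An urn contains balls of $d\ge2$ colours. At each step $m$ balls are sampled, with or without replacement, and put back. If $v$ is the vector of colour counts of the sample, then $R_i(v)$ balls of colour $i$ are added. We assume that $R(v)\in\mathbb N^d\setminus\{0\}$, that each colour is added by some sample, and that initially there are at least $m$ balls of each colour.

Write $|x|_1=\sum_i x_i$. Let $U_n$ be the composition after $n$ steps and let $Z_n=U_n/|U_n|_1$. The urn is *balanced* if $|R(v)|_1$ does not depend on $v$. Its mean field is

$$h(z)=\bar R(z)-|\bar R(z)|_1\,z,\qquad \bar R(z)=\sum_v\binom{m}{v_1,\dots,v_d}z_1^{v_1}\cdots z_d^{v_d}\,R(v).$$

Lasmar, Mailler and Selmi [12] studied this model by stochastic approximation. They left open the removal of the balance assumption. They also left open the characterisation, in terms of $R$, of the urns that converge to a deterministic limit independent of the initial composition. Mailler and Steiner [13] later gave a checkable sufficient condition, of contraction type, for balanced urns.

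Behind these questions lies a general one: *which long-term behaviours of the ODE does the random process actually have?*

### Previous results

- Limit sets are connected and internally chain recurrent, and attainable attractors are reached with positive probability (Benaïm [2]).
- Linearly unstable equilibria, repulsive equilibria and normally unstable sets are avoided. See Pemantle [17], Brandière–Duflo [7], Benaïm [2, §9], Raimond–Tarrès [20] and, for strict saddles, the recent paper [19].
- In dimension one, degenerate equilibria are well understood and can be limits [9, 18, 10]. To my knowledge, no necessary and sufficient condition was known in higher dimension.
- Benaïm and Hirsch [4] gave a complete description for Morse–Smale fields, which excludes chaos. For constant step sizes and Axiom A fields, see [1].
- Under a uniform spectral gap, the process is asymptotic to *some* solution of the ODE [5, 3]. These shadowing theorems do not describe the law of that solution.

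### New results

The main result is Theorem 1 in Section 2. It says that the shadowing solution is Lebesgue-typical, and that every positive-measure family of tame solutions occurs. It requires step $1/n$ and a regular noise covariance, so its assumptions on steps and noise are stronger than those of several results above. They hold automatically for urns, away from the boundary of the simplex. Here are the main consequences for urns.

Let $\Delta_R$ be the convex hull of the points $R(v)/|R(v)|_1$, with Lebesgue measure of its own dimension. Call $R$ *irreducible* if, for every nonempty proper set $I$ of colours, some sample with colours in $I$ adds a colour outside $I$. For $m=1$ this is the usual notion.

**Theorem A (the possible limits).** *Let $R$ be irreducible, balanced or not. For every Borel set $E$,*

$$\mathbb P(Z_n\text{ converges to a point of }E)>0$$

*if and only if the solution of $\dot z=h(z)$ converges to a point of $E$ for a set of initial points of positive measure in $\Delta_R$. Without irreducibility, the same holds for every Borel subset $E$ of the open simplex.*

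Nothing is assumed about the zeros of $h$. They may be degenerate or non-isolated.

**Theorem B (chaotic urns).** *Let $R$ be irreducible and balanced. Suppose that the chain recurrent set of $\dot z=h(z)$ in $\Delta_R$ is a finite disjoint union of basic hyperbolic sets, hyperbolic equilibria included. Then almost surely the limit set of $(Z_n)$ is one of the attractors $\Lambda$ among them, and*

$$\frac1{\log N}\sum_{n\le N}\frac1n\,\delta_{Z_n}\longrightarrow\mu_\Lambda\quad\text{weakly},$$

*where $\mu_\Lambda$ is the SRB measure of $\Lambda$. Each attractor occurs with positive probability.*

Balance can be dropped here by using the process $X_n$ and the field $F$ of Section 6 in place of $Z_n$ and $h$.

**Theorem C (undecidability).** *There are fixed $d,m$ and a computable sequence of balanced rules $R^e$, with all entries positive, such that each rule satisfies one of the following:*

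1. *From every initial composition, $Z_n\to(1/d,\dots,1/d)$ almost surely.*
2. *From every initial composition, $Z_n$ fails to converge with positive probability.*

*No algorithm decides, given $e$, which alternative holds.*

So the characterisation sought in [12] cannot be algorithmically checkable. Stability of polynomial ODEs was recently proved undecidable [11, 21]. Stability concerns all orbits, whereas the urn sees only sets of orbits of positive measure, so we give a separate reduction.

## 2. The transfer principle

### Setting

Let $F:\mathbb R^p\to\mathbb R^p$ be $C^2$, with $F$, $DF$ and $D^2F$ bounded. Let $\Phi_t$ be its flow and put $f=\Phi_1$. Let $\mathcal C$ be a closed forward invariant set. Consider an adapted $\mathcal C$-valued process

$$X_{n+1}=X_n+\frac{F(X_n)+\xi_{n+1}+r_{n+1}}{n+1},\qquad n\ge1.$$

We assume that, for constants $C$ and $\kappa\in(0,\frac12]$,

$$\mathbb E[\xi_{n+1}\mid\mathcal F_n]=0,\qquad \mathbb E[|\xi_{n+1}|^3\mid\mathcal F_n]\le C,\qquad |r_{n+1}|\le Cn^{-1/2-\kappa},$$

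$$\big\|\mathbb E[\xi_{n+1}\xi_{n+1}^{T}\mid\mathcal F_n]-\Gamma(X_n)\big\|\le Cn^{-\kappa}.$$

Here $\Gamma$ is a symmetric matrix function of class $C^1$, bounded together with its derivative. It is positive semidefinite on $\mathcal C$ and positive definite on an open set $O\subset\mathcal C$. The noise may be discrete, and $X$ need not be Markov.

Call $X$ *accessible* if, for every compact $K\subset O$,

$$\sup_{z\in K}\operatorname{dist}\big(z,\operatorname{supp}\operatorname{Law}(X_n)\big)=o(n^{-1/2}).$$

A *path* is a sequence $(x_n)_{n\ge1}$ in $\mathbb R^p$. Its *skeleton* is $(x_{n_k})_{k\ge0}$, where $n_k=\lceil e^k\rceil$. The ODE gives the paths $\gamma^y_n=\Phi_{\log n}(y)$.

Fix $\beta\in[0,\frac12)$. For paths, write $x\sim x'$ if $|x_n-x_n'|=O(n^{-b})$ for some $b>\beta$. For sequences indexed by $k$, write $z\sim z'$ if $|z_k-z_k'|=O(e^{-bk})$ for some $b>\beta$. A *$\beta$-event* is a Borel set of paths closed under $\sim$. For example, Borel statements about limits, limit sets or time averages are $0$-events.

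**Definition.** A sequence $(z_k)$ has a *gap at $b$* if there are $\eta>0$, invertible matrices $A_k=Df(z_k)+O(e^{-\eta k})$ and a projection $\Pi$ with the following property. Put $M_k=A_{k-1}\cdots A_0$ and

$$G(k,j)=\begin{cases}M_k\Pi M_j^{-1},&k\ge j,\\ -M_k(I-\Pi)M_j^{-1},&k<j.\end{cases}$$

Then for every $\varepsilon>0$ there is $C_\varepsilon$ such that

$$\|G(k,j)\|\le C_\varepsilon\,e^{\varepsilon j-b(k-j)-\eta|k-j|}\qquad(k,j\ge0).$$

The sequence is *$\beta$-tame* if it has a gap at some $b\in(\beta,\frac12)$. A path is $\beta$-tame if its skeleton is.

This is a nonuniform exponential dichotomy, as in Pesin theory. Tangent directions split into those that contract faster than $n^{-b}$ and those that contract more slowly or expand. Either part may be trivial. Tameness is preserved by $\sim$.

**Theorem 1 (transfer principle).**

**(a)** *Almost surely, if $X$ is $\beta$-tame, then $X\sim\gamma^y$ for some $y$.*

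*Let $\mathcal A$ be a $\beta$-event consisting of bounded $\beta$-tame paths whose limit sets lie in $O$.*

**(b)** *If $\mathbb P(X\in\mathcal A)>0$, then $\operatorname{Leb}\{y:\gamma^y\in\mathcal A\}>0$.*

**(c)** *If $X$ is accessible, the converse of (b) holds.*

Part (a) is a nonuniform version of the shadowing results in [5, 3]. The main new content is in (b) and (c). Section 8 shows that the number $\frac12$ in the definition of tameness cannot be increased.

### Tame paths

**Lemma 2.**

(i) *Suppose $(z_k)$ is Lyapunov regular. That is, for $M_k=Df(z_{k-1})\cdots Df(z_0)$ and some basis $(v_i)$, we have $k^{-1}\log|M_kv_i|\to\lambda_i$ and $k^{-1}\log|\det M_k|\to\sum_i\lambda_i$. Then $(z_k)$ is $\beta$-tame for every $\beta<\frac12$.*

(ii) *Let $\Lambda$ be a compact $f$-invariant set with a continuous invariant splitting $E\oplus E'$ such that, for some $\eta>0$ and all $k\ge0$,*

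$$\|Df^k|_E\|\le Ce^{-(b+\eta)k},\qquad\|Df^{-k}|_{E'}\|\le Ce^{(b-\eta)k}.$$

*If $\operatorname{dist}(z_k,\Lambda)\to0$ and $z_{k+1}-f(z_k)\to0$, then $(z_k)$ has a gap at $b$.*

*Proof.* (i) Let $(v_i^*)$ be the dual basis. Cramer's rule and Hadamard's inequality give

$$|v_i^*M_j^{-1}|\le \frac{C\prod_{l\ne i}|M_jv_l|}{|\det M_j|}=e^{-\lambda_ij+o(j)}.$$

Hence $\|M_kv_iv_i^*M_j^{-1}\|\le C_\varepsilon e^{\lambda_i(k-j)+\varepsilon|k-j|+2\varepsilon j}$. Choose $b\in(\beta,\frac12)$ different from every $-\lambda_i$, and take $\Pi=\sum_{\lambda_i<-b}v_iv_i^*$.

(ii) Choose $q_k\in\Lambda$ with $q_k-z_k\to0$. Let $B_k$ be the block-diagonal part of $Df(q_k)$ with respect to the splittings at $q_k$ and $q_{k+1}$. Then $B_k-Df(z_k)\to0$. Also, for each fixed $N$, we have $B_{k+N-1}\cdots B_k-Df^N(q_k)\to0$.

Taking $N$ large shows that $(e^bB_k)$ has a uniform exponential dichotomy on a half-line. Such dichotomies persist under uniformly small perturbations, by the roughness theorem [16, Ch. 2]. So $(e^bDf(z_k))$ has one on a later half-line. It extends back to $k=0$ by invertibility. ∎

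If $\Lambda$ is a fixed point of $f$ or a periodic orbit of the flow, however degenerate, the splitting in (ii) exists for all but finitely many $b$. If $\Lambda$ is a hyperbolic set of the flow, it exists for all small $b>0$, with $E$ the stable bundle.

The proof of Theorem 1 has two parts. Section 3 replaces the process, in total variation, by a Gaussian Markov chain. Section 4 then freezes the Gaussian noise and compares the resulting deterministic system with the ODE.

## 3. Replacing the process by a Gaussian chain

In this section, write

$$x_k=X_{n_k},\qquad\sigma_k=e^{-k/2},\qquad \Delta_k=\frac{x_{k+1}-f(x_k)}{\sigma_k},\qquad\mathbb E_k=\mathbb E[\,\cdot\mid\mathcal F_{n_k}].$$

With $J_s(x)=D\Phi_{1-s}(\Phi_sx)$, define

$$\Sigma(x)=\int_0^1e^{-s}J_s(x)\,\Gamma(\Phi_sx)\,J_s(x)^T\,ds.$$

This function is $C^1$ with bounded derivative. It is positive semidefinite on $\mathcal C$ and positive definite on $O$.

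**Lemma 3.** (i) *Almost surely, for every $b<\frac12$,*

$$\max_{n_k\le n\le n_{k+1}}|X_n-\Phi_{\log n-k}(x_k)|=O(e^{-bk}).$$

(ii) *For every $\varphi\in C^3_b(\mathbb R^p)$,*

$$\Big|\mathbb E_k\varphi(\Delta_k)-\int\varphi\,d\mathcal N(0,\Sigma(x_k))\Big|\le Ce^{-\kappa k}\|\varphi\|_{C^3}.$$

*Proof.* For $n_k\le n\le n_{k+1}$, put

$$t_n=\sum_{j=n_k+1}^n\frac1j=\log n-k+O(e^{-k}),\qquad y_n=\Phi_{t_n}(x_k).$$

Since $y_{n+1}=y_n+F(y_n)/(n+1)+O(n^{-2})$, the inequalities of Gronwall and Doob give

$$\mathbb E_k\max_n|X_n-y_n|^2\le C\sigma_k^2.\tag{1}$$

Markov's inequality and Borel–Cantelli prove (i).

Let $\psi_n=\Phi_{t_{n_{k+1}}-t_n}$. Then $\psi_n=\psi_{n+1}\circ\Phi_{1/(n+1)}$, so Taylor's formula gives

$$\psi_{n+1}(X_{n+1})-\psi_n(X_n)=D\psi_{n+1}(\Phi_{1/(n+1)}X_n)\frac{\xi_{n+1}}{n+1}+O\big(n^{-3/2-\kappa}+n^{-2}|\xi_{n+1}|^2\big).$$

Sum over $n_k\le n<n_{k+1}$. The left side sums to $x_{k+1}-f(x_k)+O(\sigma_k^2)$. Replacing $\Phi_{1/(n+1)}X_n$ by $y_{n+1}$ changes the right side by a martingale of conditional $L^2$ norm $O(\sigma_k^2)$, by (1). Therefore

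$$\mathbb E_k\Big|\Delta_k-\sum_nB_n\xi_{n+1}\Big|\le Ce^{-\kappa k},\qquad B_n=\frac{D\psi_{n+1}(y_{n+1})}{(n+1)\sigma_k}.$$

There are $O(\sigma_k^{-2})$ terms. Each $B_n$ is $\mathcal F_{n_k}$-measurable and has norm $O(\sigma_k)$.

Now use Lindeberg's method. Starting from the last term, replace each $\xi_{n+1}$ by a conditionally independent centred Gaussian vector of covariance $\Gamma(y_n)$. By Taylor's formula and (1), each replacement changes the conditional expectation of $\varphi$ by at most

$$C\|\varphi\|_{C^3}\big(\sigma_k^2(e^{-\kappa k}+\sigma_k)+\sigma_k^3\big).$$

The final Gaussian vector has covariance $\sum_nB_n\Gamma(y_n)B_n^T$. This is a Riemann sum equal to $\Sigma(x_k)+O(e^{-k})$, which proves (ii). ∎

One-step Gaussian approximation is a known route to densities; compare [8]. Here we combine it with a small blur of the observations, which controls the whole future of the process. Let $(\zeta_k)$ be independent standard Gaussian vectors, independent of all the $\mathcal F_n$. Set

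$$\delta_k=e^{-\kappa k/4},\qquad \tilde x_k=x_k+\sigma_k\delta_k\zeta_k,\qquad\mathcal H_k=\mathcal F_{n_k}\vee\sigma(\zeta_0,\dots,\zeta_k).$$

Almost surely $(\tilde x_k)\sim(x_k)$.

Fix a compact $K\subset O$. Take a smooth cutoff $0\le\chi\le1$, compactly supported in $O$ and equal to $1$ on $K$. Put $S=(\chi\Sigma+(1-\chi)I)^{1/2}$. Then $S$ is $C^1$, and $S$, $S^{-1}$ and $DS$ are bounded. Let $\mathbf Q_{k,z}$ be the law of the chain

$$Y_k=z,\qquad Y_{j+1}=f(Y_j)+\sigma_jS(Y_j)N_j\quad(j\ge k),\tag{2}$$

where the $N_j$ are independent standard Gaussian vectors.

**Lemma 4.** *If $\mathcal B$ is a Borel set of sequences $(z_j)_{j\ge k}$ that stay in $K$, then*

$$\big|\mathbb P((\tilde x_j)_{j\ge k}\in\mathcal B\mid\mathcal H_k)-\mathbf Q_{k,\tilde x_k}(\mathcal B)\big|\le C\delta_k(1+|\zeta_k|).$$

*Proof.* We have $\tilde x_{j+1}=f(x_j)+\sigma_j(\Delta_j+\delta'\zeta_{j+1})$, where $\delta'=e^{-1/2}\delta_{j+1}$. Convolving a measurable function bounded by $1$ with $\mathcal N(0,\delta'^2I)$ gives a function of $C^3$ norm $O(\delta_j^{-3})$. By Lemma 3(ii), the law of $\tilde x_{j+1}$ given $\mathcal H_j$ is therefore within total variation distance $Ce^{-\kappa j}\delta_j^{-3}=C\delta_j$ of

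$$\mathcal N\big(f(x_j),\,\sigma_j^2(\Sigma(x_j)+\delta'^2I)\big).$$

Suppose $\tilde x_j\in K$. Compare this law with $\mathcal N(f(\tilde x_j),\sigma_j^2\Sigma(\tilde x_j))$, the transition law of (2) from $\tilde x_j$. After rescaling by $\sigma_j$, the means and covariances differ by $O(\delta_j(1+|\zeta_j|))$. Since $\Sigma$ is uniformly positive definite on $K$, the total variation distance obeys the same bound.

Couple $\tilde x$ and $Y$ maximally at each step until they differ or leave $K$. The conditional probability that they differ first is at most $\sum_{j\ge k}C\delta_j\,\mathbb E[1+|\zeta_j|\mid\mathcal H_k]$. This gives the stated bound. ∎

## 4. Positive measure survives decaying perturbations

Call a sequence $g=(g_k)_{k\ge0}$ of $C^1$ diffeomorphisms of $\mathbb R^p$ *admissible* if $\|g_k-f\|_{C^1}=O(e^{-bk})$ for every $b<\frac12$. A *$g$-orbit* is a sequence with $x_{k+1}=g_k(x_k)$. We measure sets of orbits by the Lebesgue measure of their positions at a fixed time. Positivity of this measure does not depend on the time chosen.

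**Proposition 5.** *Let $g$ and $g'$ be admissible.*

(i) *Every $\beta$-tame $g$-orbit is equivalent under $\sim$ to some $g'$-orbit.*

(ii) *Let $\mathcal B$ be a Borel set of $\beta$-tame sequences, closed under $\sim$. If the $g$-orbits in $\mathcal B$ have positive measure, then so do the $g'$-orbits in $\mathcal B$.*

This is a relative of the absolute continuity of stable foliations, due to Anosov, Sinai and Pesin. We prove it directly, by matching orbits through a finite boundary value problem whose Jacobian is bounded independently of the time horizon.

*Proof.* **Step 1: uniform constants.** For each $\beta$-tame $g$-orbit $x$, there are rationals $b\in(\beta,\frac12)$ and $\varepsilon$ with $0<3\varepsilon<\min(b,\frac12-b)$, an integer $L\ge1$, and data $(A_k),\Pi$ such that

$$\|A_k-Df(x_k)\|\le Le^{-3\varepsilon k},\qquad\|A_k^{-1}\|\le L,\qquad\|G(k,j)\|\le Le^{\varepsilon j-b(k-j)-2\varepsilon|k-j|}.\tag{3}$$

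For fixed $(b,\varepsilon,L)$, the triples $(x_0,(A_k),\Pi)$ satisfying (3), with $x_0$ in a given compact set, form a compact set in the product topology. There are countably many choices of $(b,\varepsilon,L)$. So in case (ii) we can fix one choice, and a compact set $B$ of $g$-orbits in $\mathcal B$ that has positive measure and whose members all satisfy (3). In case (i), let $B$ consist of the given orbit.

We will fix a large time $\ell$ and measure orbits by their positions at time $\ell$. Constants $C$ below do not depend on $\ell$, on the horizon $n$, or on the orbit in $B$. Put

$$\|v\|_n=\max_{\ell\le k\le n}e^{bk}|v_k|.$$

Let $V_n$ be the set of $g'$-orbits $y$ such that $\|y-x\|_n\le1$ for some $x\in B$. We claim that, for all large $n$,

$$V_n\ne\emptyset,\qquad\operatorname{Leb}(V_n)\ge16^{-p}\operatorname{Leb}(B).\tag{4}$$

This suffices. The sets $V_n$ are compact and decreasing, so their intersection also satisfies (4). By compactness of $B$, each $y$ in the intersection satisfies $|y_k-x_k|\le e^{-bk}$ for all $k\ge\ell$, for a single $x\in B$. Hence $y\sim x$.

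**Step 2: the linear boundary value problem.** Fix $x\in B$ and its data. Let $E_\ell=M_\ell\operatorname{im}\Pi$, $E_n'=M_n\ker\Pi$ and $s=\operatorname{rank}\Pi$. By the Cauchy–Binet formula, there are coordinate projections $P:\mathbb R^p\to\mathbb R^s$ and $P':\mathbb R^p\to\mathbb R^{p-s}$ with

$$|Pa|\ge2^{-p}|a|\quad(a\in E_\ell),\qquad|P'a'|\ge2^{-p}|a'|\quad(a'\in E_n').\tag{5}$$

There are at most $4^p$ possible pairs $(P,P')$. We show that, for $n$ large in terms of $\ell,L,\varepsilon,p$, the problem

$$v_{k+1}-A_kv_k=w_{k+1}\quad(\ell\le k<n),\qquad Pv_\ell=0,\qquad P'v_n=0$$

has a unique solution $v_k=\sum_{j=\ell+1}^n\hat G(k,j)w_j$, and that

$$\|\hat G(k,j)\|\le Ce^{2\varepsilon j-b(k-j)}.\tag{6}$$

Multiplying $v_k$ and $w_k$ by $e^{bk}$, and $A_k$ by $e^b$, reduces this to the case $b=0$. Suppose that only $w_j=w$ is nonzero. The general solution of the recursion is

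$$v_k=G(k,j)w+M_kM_\ell^{-1}a+M_kM_n^{-1}a',\qquad a\in E_\ell,\quad a'\in E_n'.$$

By (3), the last two terms have norms at most $Le^{\varepsilon\ell-2\varepsilon(k-\ell)}|a|$ and $Le^{\varepsilon n-2\varepsilon(n-k)}|a'|$.

The boundary conditions form a square linear system for $(a,a')$. By (5), any solution satisfies

$$|a|\le C\big(e^{\varepsilon j}|w|+e^{2\varepsilon\ell-\varepsilon n}|a'|\big),\qquad|a'|\le Ce^{-2\varepsilon n}\big(e^{3\varepsilon j}|w|+e^{3\varepsilon\ell}|a|\big).$$

For large $n$, these inequalities give $|a|\le Ce^{\varepsilon j}|w|$ and $e^{\varepsilon n}|a'|\le Ce^{2\varepsilon j}|w|$. Taking $w=0$ shows that the system is injective, hence invertible. Substituting the two bounds proves (6).

**Step 3: the nonlinear problem.** The sequence $y=x+v$ is a $g'$-orbit on $[\ell,n]$ exactly when

$$v_{k+1}-A_kv_k=W_k(v_k),\qquad W_k(u)=g_k'(x_k+u)-g_k(x_k)-A_ku.$$

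Admissibility, (3) and the choice of $\varepsilon$ give

$$|W_k(0)|\le Ce^{-(b+3\varepsilon)k},\qquad\|DW_k(u)\|\le Ce^{-3\varepsilon k}\quad\text{for }|u|\le2e^{-bk}.\tag{7}$$

Consider the map $v\mapsto\big(\sum_{j=\ell}^{n-1}\hat G(k,j+1)W_j(v_j)\big)_k$ on the ball $\|v\|_n\le2$. By (6) and (7), its Lipschitz constant and the norm of its value at $0$ are at most $C\sum_{j\ge\ell}e^{-\varepsilon j}$. Choose $\ell$ so that this is at most $\frac14$.

By the contraction principle, there is a unique $g'$-orbit $y=H(x)$ with

$$\|y-x\|_n\le2,\qquad Py_\ell=Px_\ell,\qquad P'y_n=P'x_n.\tag{8}$$

It satisfies $\|y-x\|_n\le\frac13$, so $V_n\neq\emptyset$. The same argument with $g'=g$ shows that the only $g$-orbit $y$ satisfying (8) is $x$ itself.

**Step 4: Jacobians.** For matrices $J=(J_k)$, let $\mathcal L_J$ be the linear map

$$(v_\ell,\dots,v_n)\longmapsto\big(Pv_\ell,\ P'v_n,\ (v_{k+1}-J_kv_k)_{\ell\le k<n}\big).$$

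Take $v_\ell$ and the vectors $v_{k+1}-J_kv_k$ as new coordinates. This substitution has determinant $1$ and makes $\mathcal L_J$ block triangular. Therefore

$$\det\mathcal L_J=\det\begin{pmatrix}P\\P'J_{n-1}\cdots J_\ell\end{pmatrix}.\tag{9}$$

Let $J_k$ be either $Dg_k(x_k)$ or $Dg'_k(y_k)$, where $y=H(x)$. In both cases $\|J_k-A_k\|\le Ce^{-3\varepsilon k}$. By Step 2, $\mathcal L_A$ is invertible and $\mathcal L_A^{-1}\mathcal L_J=I-T$. The blocks of $T$ are

$$T(k,j)=\hat G(k,j+1)(J_j-A_j)\quad(j<n),\qquad T(k,n)=0.$$

After conjugation by the weights $e^{bk}$, block $(k,j)$ has norm at most $Ce^{-\varepsilon j}$. Take $\ell$ large enough that these bounds sum over $j\ge\ell$ to at most $\frac12$. Then $T$ has spectral radius at most $\frac12$. Expanding the trace over cycles of blocks gives $|\operatorname{tr}T^q|\le p2^{-q}$. Hence

$$|\log\det(I-T)|\le\sum_{q\ge1}\frac{p\,2^{-q}}q=p\log2.\tag{10}$$

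Define $\Theta(x_\ell)=(Px_\ell,P'x_n)$ along $g$-orbits and $\Theta'(y_\ell)=(Py_\ell,P'y_n)$ along $g'$-orbits. By (9) and (10), both $\det D\Theta(x)$ and $\det D\Theta'(H(x))$ are within a factor $2^p$ of $\det\mathcal L_A\ne0$.

**Step 5: change of variables.** For a given pair $(P,P')$, the orbits in $B$ that admit data satisfying (3) and (5) form a compact set. One of these sets, say $B'$, has measure at least $4^{-p}\operatorname{Leb}(B)$.

The map $H$ is injective on $B'$. Indeed, $H(x)=H(\bar x)$ implies $\Theta(x)=\Theta(\bar x)$ and $\|x-\bar x\|_n\le\frac23$, so $x=\bar x$ by the last sentence of Step 3.

By uniqueness in (8), near each point of $B'$ the map $H$ agrees on $B'$ with a local $C^1$ diffeomorphism $(\Theta')^{-1}\circ\Theta$. By Step 4, its Jacobian on $B'$ is at least $4^{-p}$. Thus

$$\operatorname{Leb}(V_n)\ge\operatorname{Leb}(H(B'))\ge4^{-p}\operatorname{Leb}(B').$$

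This proves (4). ∎

## 5. Proof of Theorem 1, and consequences

**Proof of (a).** By Lemma 3(i), almost surely the maps $g_k=f+(x_{k+1}-f(x_k))$ form an admissible sequence. The skeleton of $X$ is a $g$-orbit. Apply Proposition 5(i) with $g_k'=f$, and use Lemma 3(i) between the times $n_k$.

**Proof of (b) and (c).** By a countable decomposition, we may assume that all limit sets of paths in $\mathcal A$ lie in one compact set $K_0\subset O$. Let $K\subset O$ be a compact neighbourhood of $K_0$, and use it to define the chain (2).

For a sequence $z$, define a path by $\iota(z)_n=\Phi_{\log n-k}(z_k)$ for $n_k\le n<n_{k+1}$. Let $\mathcal B=\iota^{-1}(\mathcal A)$. This is a Borel set of $\beta$-tame sequences approaching $K_0$. It is closed under $\sim$, so in particular it is a tail event. By Lemma 3(i), almost surely $X\in\mathcal A$ if and only if $\tilde x\in\mathcal B$. Also, $\gamma^y\in\mathcal A$ if and only if $(f^ky)_k\in\mathcal B$.

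The transition laws of (2) are equivalent to Lebesgue measure. So whether $\mathbf Q_{k,z}(\mathcal B)>0$ does not depend on $(k,z)$, and we write this condition as $\mathbf Q(\mathcal B)>0$. We first show that

$$\mathbf Q(\mathcal B)>0\iff\operatorname{Leb}\{y:\gamma^y\in\mathcal A\}>0.\tag{11}$$

Start the chain at time $0$. The events $\Omega_k=\{|N_j|\le j\text{ for all }j\ge k\}$ increase to an almost sure event. For large $k$, on $\Omega_k$, the maps

$$g_j=f\quad(j<k),\qquad g_j=f+\sigma_jS(\cdot)N_j\quad(j\ge k)$$

are small $C^1$ perturbations of $f$. They are therefore diffeomorphisms, and they form an admissible sequence. The point $Y_k$ is independent of $(N_j)_{j\ge k}$, and its law is equivalent to Lebesgue measure.

Apply Proposition 5(ii) in both directions. On $\Omega_k$, the conditional probability of $\mathcal B$ given $(N_j)_{j\ge k}$ is positive exactly when the right side of (11) holds. This proves (11).

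Let $\mathcal B_k=\mathcal B\cap\{z_j\in K\text{ for all }j\ge k\}$. These events increase to $\mathcal B$, and $\mathcal B_k$ depends only on $(z_j)_{j\ge k}$.

For (b), choose $j$ with $\mathbb P(\tilde x\in\mathcal B_j)>0$. On this event, Lévy's zero–one law gives $\mathbb P(\tilde x\in\mathcal B_j\mid\mathcal H_k)\to1$, and hence $\mathbb P(\tilde x\in\mathcal B_k\mid\mathcal H_k)\to1$. The error in Lemma 4 tends to zero almost surely. So $\mathbf Q(\mathcal B)>0$, and (11) applies.

For (c), suppose $\mathbf Q(\mathcal B)>0$. Lévy's law for the chain gives a deterministic sequence $z\in\mathcal B$ with $\mathbf Q_{k,z_k}(\mathcal B_k)\to1$. By accessibility, there are events in $\mathcal H_k$ of positive probability on which $|\zeta_k|\le1$ and $|\tilde x_k-z_k|=o(\sigma_k)$, uniformly.

On these events, for large $k$, both $\tilde x_k$ and $z_k$ lie in $K$. The transition laws of (2) from these two points differ by $o(1)$ in total variation. Thus $\mathbf Q_{k,\tilde x_k}(\mathcal B_k)=1-o(1)$, and Lemma 4 gives $\mathbb P(\tilde x\in\mathcal B)>0$. ∎

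### Consequences

Assume from now on that $X$ is accessible. This is used only to prove that events have positive probability. We tacitly intersect all events with the condition $z_{k+1}-f(z_k)\to0$ on the skeleton. This condition holds for every $\gamma^y$ and almost surely for $X$.

**Corollary 6 (limits).** *For every Borel set $E\subset O$,*

$$\mathbb P\big(\lim_n X_n\text{ exists and lies in }E\big)>0\iff\operatorname{Leb}\{y:\lim_{t\to\infty}\Phi_ty\text{ exists and lies in }E\}>0.$$

*Proof.* Convergent paths are tame by Lemma 2(ii). ∎

For example, let $F=-\nabla V$ near $0\in O\subset\mathbb R^2$. For $V=x^3+y^3$, the origin is a limit with positive probability, since its local basin contains a quadrant. For $V=x^3-3xy^2$, it is almost surely not the limit, since the flow preserves area near it. Both Hessians vanish at the origin.

**Corollary 7 (hyperbolic sets).** *Let $\Lambda\subset O$ be a basic hyperbolic set. The event $\{\operatorname{dist}(X_n,\Lambda)\to0\}$ has positive probability if and only if $\Lambda$ is an attractor. In that case, almost surely on this event, the limit set of $X$ is $\Lambda$ and*

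$$\frac1{\log N}\sum_{n\le N}\frac1n\,\delta_{X_n}\to\mu_\Lambda.$$

*Proof.* Bowen and Ruelle [6, §5] proved the following for $C^2$ flows. The set of points attracted to $\Lambda$ has positive measure if and only if $\Lambda$ is an attractor. In that case, the time averages of almost every such point converge to $\mu_\Lambda$, which has support $\Lambda$. For hyperbolic equilibria, the same statements follow from the stable manifold theorem.

Logarithmic averages along $\gamma^y$ have the same limits as time averages along $\Phi_ty$. Paths attracted to $\Lambda$ are $0$-tame by Lemma 2(ii). Apply Theorem 1 to the event of attraction, and to the event of attraction without convergence of the averages to $\mu_\Lambda$. ∎

Uniform hyperbolicity is not needed for the positive-probability statement. Suppose that a set of points of positive measure have orbits that are exponentially asymptotic to Lyapunov regular, $\mu$-generic orbits in a compact subset of $O$. This is the usual situation for a nonuniformly hyperbolic SRB measure $\mu$; see [22]. Take a compact subset of positive measure, and apply Theorem 1(c) to the $\sigma$-compact set of paths equivalent to its orbits. It follows that $X$ equidistributes according to $\mu$ with positive probability.

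**Corollary 8 (weak contraction).** *Suppose that $\mathcal C$ is compact, that $\Phi_1(\mathcal C)\subset O$, and that*

$$\langle DF(x)v,v\rangle\ge-b_0|v|^2\qquad(x\in\mathcal C,\ v\in\mathbb R^p)$$

*for some $b_0<\frac12$. Then for every $\beta<\frac12$ and every $\beta$-event $\mathcal A$,*

$$\mathbb P(X\in\mathcal A)>0\iff\operatorname{Leb}\{y:\Phi_ty\in\mathcal C\text{ for large }t,\ \gamma^y\in\mathcal A\}>0.$$

*Proof.* By Lemma 3(i), the limit set of $X$ lies in $\Phi_1(\mathcal C)$. An orbit approaches $\Phi_1(\mathcal C)$ if and only if it enters $\mathcal C$. On $\mathcal C$ we have $\|(Df)^{-1}\|\le e^{b_0}$. So every path approaching $\Phi_1(\mathcal C)$ has a gap at each $b>b_0$, with $\Pi=0$. Apply Theorem 1 to the paths in $\mathcal A$ that approach $\Phi_1(\mathcal C)$. ∎

The freedom to take $\beta>0$ also gives second-order information. The next corollary covers the slow regime that was left open for unbalanced urns in [12].

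**Corollary 9 (second-order limits).** *Let $\theta\in O$ be an equilibrium. Let $-\lambda$ be an eigenvalue of $DF(\theta)$ of maximal real part, with left eigenvector $w$, and suppose that $0<\operatorname{Re}\lambda<\frac12$. Conditionally on $X_n\to\theta$, the quantity $n^\lambda w(X_n-\theta)$ converges almost surely. Its limit has a density on $\mathbb R$ if $\lambda$ and $w$ are real, and on $\mathbb C$ if $\lambda$ is not real.*

*Proof.* On the basin of $\theta$, both $|\Phi_ty-\theta|$ and $\|D\Phi_t(y)\|$ are $O(e^{-(\operatorname{Re}\lambda-\varepsilon)t})$, locally uniformly in $y$. Hence

$$\partial_t\big[e^{\lambda t}w(\Phi_ty-\theta)\big]=e^{\lambda t}w\big[F(\Phi_ty)-DF(\theta)(\Phi_ty-\theta)\big]$$

is exponentially small in $C^1_{\rm loc}$. So $e^{\lambda t}w(\Phi_ty-\theta)$ converges to a $C^1$ function $\psi(y)$, with $D\psi(\theta)=w$ and $\psi\circ\Phi_t=e^{-\lambda t}\psi$.

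It follows that $\psi$ is a submersion on the whole basin, so preimages of null sets are null. Apply Theorem 1(a) and (b) with $\beta=\operatorname{Re}\lambda$. ∎

## 6. Urns: proofs of Theorems A and B

Let $\mathcal C$ be the convex hull of the vectors $R(v)$. Identify its affine hull with $\mathbb R^p$, and let $O$ be its interior there. The case $p=0$ is trivial. Put

$$X_n=\frac{U_n-U_0}{n}\in\mathcal C,\qquad\pi(x)=\frac{x}{|x|_1},\qquad F(x)=\bar R(\pi x)-x.$$

If $v_{n+1}$ is the next sample, then $X_{n+1}-X_n=(R(v_{n+1})-X_n)/(n+1)$. The step size is deterministic whether or not the urn is balanced.

We have $Z_n=\pi X_n+O(1/n)$. With either sampling scheme, the conditional law of $v_{n+1}$ is within $O(1/n)$ of the multinomial law with parameters $(m,\pi X_n)$. Let $\Gamma(x)$ be the covariance of $R(v)$ under the multinomial law with parameters $(m,\pi x)$. Cut off $F$ and $\Gamma$ outside a neighbourhood of $\mathcal C$. The set $\mathcal C$ is forward invariant by convexity.

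Points of $O$ have positive coordinates. At such points every sample has positive probability, so $\Gamma$ is positive definite. Thus the assumptions of Section 2 hold with $\kappa=\frac12$.

Every finite sequence of samples has positive probability. The support of $X_n$ is therefore $O(1/n)$-dense in $\mathcal C$, and $X$ is accessible. **So Theorem 1 applies to every urn of Section 1.**

Suppose now that $R$ is irreducible. A solution in $\mathcal C$ satisfies

$$x(t)=e^{-t}x(0)+\int_0^te^{s-t}\bar R(\pi x(s))\,ds.\tag{12}$$

Its set of positive coordinates never decreases. By irreducibility, whenever this set is proper it increases immediately. So all coordinates are positive for $t>0$. Then $\bar R(\pi x(s))\in O$ for $s>0$, and (12) gives $\Phi_1(\mathcal C)\subset O$. In particular, the limit sets of $X$ and of all solutions in $\mathcal C$ lie in $O$.

**Proof of Theorem A.** Along a solution, $z=\pi x$ satisfies $\dot z=h(z)/|x|_1$. This is the equation $\dot z=h(z)$ with a time change whose speed is bounded above and below.

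By the preceding paragraph, we may assume in both cases that $E$ lies in the open simplex. If $Z_n\to\theta\in E$, then $X_n\to\bar R(\theta)\in O$, by the martingale law of large numbers. If $\pi x(t)\to\theta\in E$, then $x(t)\to\bar R(\theta)$, by (12). So convergence to a point of $E$ corresponds exactly to convergence to a point of $O\cap\pi^{-1}E$.

Apply Corollary 6 to this set. A solution converging to a point of $O$ eventually lies in $O$. So we may restrict the initial points to $O$ without affecting positivity of the measure. Finally, $\pi$ is a submersion of $O$ onto the relative interior of $\Delta_R$. Hence a Borel subset of $\Delta_R$ is null if and only if its preimage in $O$ is null. ∎

**Proof of Theorem B.** The limit set of $X$ is connected and internally chain recurrent [2, Theorem 5.7]. It therefore lies in a single basic set. All the basic sets lie in $\Phi_1(\mathcal C)\subset O$, so Corollary 7 applies. In the balanced case, $\pi$ is a dilation that carries $F$ to a positive constant multiple of $h$. ∎

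## 7. Undecidability: proof of Theorem C

By the Davis–Putnam–Robinson–Matiyasevich theorem [14], there is a computable sequence of integer polynomials $D_e$ for which the existence of an integer zero is undecidable. They can be taken to have a fixed number $\nu$ of variables and degree at most a fixed $q_0$.

Write $D=D_e$. Compute a positive integer $K$ such that $M(a)=K(1+|a|^2)^{q_0}$ satisfies

$$|D(a)-D(b)|^2\le M(a)\,|a-b|_\infty^2\qquad\text{whenever }|a-b|_\infty\le1.\tag{13}$$

### Step 1: detecting integers by resonance

Let $u=(a,s,w,\zeta)\in\mathbb R^\nu\times\mathbb R\times\mathbb C^\nu\times\mathbb C^\nu$, and write $\delta=s^2$. Define a polynomial system $\dot u=V(u)$ by

$$\dot a=0,\qquad\dot s=0,\qquad\dot w_j=iw_j(w_j-1),\qquad\dot\zeta_j=(ia_j-\delta)\zeta_j+\delta w_j.$$

Each $\zeta_j$ is a damped oscillator of frequency $a_j$, driven by a signal that contains only integer frequencies. Define the polynomial

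$$g(u)=\sum_{j=1}^\nu\big(1-|\zeta_j|^2+10\delta^2\big)+D(a)^2+\delta^2M(a)-\tfrac14.$$

Call $u$ *generic* if $s\ne0$ and, for all $j$, $w_j\notin\{0,1\}$ and $\operatorname{Re}w_j\ne\frac12$. Generic points form an open set of full measure.

**Lemma 10.** *From every generic point, the solution is bounded for $t\ge0$, and the time average $\bar g$ of $g$ exists. If $D$ has no integer zero, then $\bar g>0$ at every generic point. Otherwise, $\bar g<0$ on a nonempty open set of generic points.*

*Proof.* We have $w_j(t)=(1-q_je^{it})^{-1}$, where $q_j=1-1/w_j(0)$ and $|q_j|\notin\{0,1\}$. Its nonzero Fourier coefficients are $c_{j,n}=q_j^n$ for $n\ge0$ if $|q_j|<1$, and $c_{j,n}=-q_j^n$ for $n<0$ if $|q_j|>1$. In both cases $|c_{j,n}|\le1$.

The function $\zeta_j$ approaches a periodic solution exponentially fast. By Parseval's identity, the time average of $|\zeta_j|^2$ is

$$\phi_j=\sum_{n\in\mathbb Z}|c_{j,n}|^2\frac{\delta^2}{\delta^2+(n-a_j)^2}.$$

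Let $b_j$ be an integer nearest to $a_j$, and put $\rho_j=|a_j-b_j|$. Since $2\sum_{k\ge1}(k-\frac12)^{-2}=\pi^2<10$, we have $\phi_j\le\delta^2/(\delta^2+\rho_j^2)+10\delta^2$. Hence

$$\bar g\ge\sum_j\frac{\rho_j^2}{\delta^2+\rho_j^2}+D(a)^2+\delta^2M(a)-\frac14.$$

If $\bar g\le0$, then every $\rho_j<\delta$, and also $|D(a)|\le\frac12$ and $\delta\sqrt{M(a)}\le\frac12$. By (13), $|D(b)|<1$, so $D(b)=0$.

Conversely, suppose $D(b)=0$ with $b\in\mathbb Z^\nu$. Choose $|q_j|<1$ if $b_j\ge0$, and $|q_j|>1$ otherwise. Then

$$\phi_j\ge|q_j|^{2b_j}\frac{\delta^2}{\delta^2+(a_j-b_j)^2}.$$

This gives a continuous upper bound for $\bar g$. The bound is negative when $a=b$, $\delta$ is small and every $|q_j|$ is close to $1$. It remains negative nearby. ∎

### Step 2: turning the sign of $\bar g$ into convergence

We use a homogeneous lift, as in [11], and add a damping term. Let $Y=(r,y)\in\mathbb R\times\mathbb R^{5\nu+1}=\mathbb R^p$. Fix an even integer $N$, independent of $e$, that exceeds the degrees of $V$ and $g$. For rational $\alpha>0$, set

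$$F_\alpha(Y)=\alpha r^N\Big[\big(0,\,rV(y/r)\big)-g(y/r)\,Y\Big]-|Y|^{N+2}\,Y.$$

This is a polynomial field of degree $N+3$ with rational coefficients. For $r\ne0$, put $u=y/r$ and change time by $d\tau=\alpha r^Ndt$. The equation $\dot Y=F_\alpha(Y)$ becomes

$$\frac{du}{d\tau}=V(u),\qquad\frac{d\log|r|}{d\tau}=-g(u)-\frac{r^2}{\alpha}\,(1+|u|^2)^{N/2+1}.\tag{14}$$

Let $u(0)$ be generic. Then $u$ is bounded, and by (14) $r$ is bounded and never vanishes. So $t$ ranges over $[0,\infty)$ as $\tau$ does.

If $\bar g>0$, then $r\to0$, and hence $Y\to0$.

If $\bar g<0$, then $r$ cannot tend to $0$, since (14) would then force $\log|r|\to+\infty$. Nor can $Y$ converge to a point with $r\neq0$, since $w_1$ is periodic and nonconstant. So $Y$ does not converge.

By Lemma 10, for every $\alpha>0$:

- If $D$ has no integer zero, almost every solution tends to $0$.
- If $D$ has an integer zero, every neighbourhood of $0$ contains a nonempty open set of points whose solutions do not converge.

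### Step 3: realising the field by an urn

Let $d=p+1$ and $\theta=(1/d,\dots,1/d)$. Use $Y=(z_i-1/d)_{i\le p}$ as Euclidean coordinates on the hyperplane $|z|_1=1$, and regard $F_\alpha$ as a vector field on that hyperplane. On the simplex we have $|Y|<1$.

The field $F_0(z)=-|Y|^{N+2}(z-\theta)$ does not depend on $e$. Fix a rational $\epsilon\in(0,1)$ with $\epsilon\|DF_0\|\le\frac18$ on the simplex. The point

$$z+\epsilon F_0(z)=(1-\epsilon|Y|^{N+2})\,z+\epsilon|Y|^{N+2}\,\theta$$

has strictly positive coordinates for every $z$ in the simplex.

Pólya's positivity theorem states that a homogeneous polynomial that is positive on the simplex has all its coefficients positive after multiplication by a large enough power of $|z|_1$. So there is $m\ge N+3$, independent of $e$, such that in the unique expansion

$$z+\epsilon F_\alpha(z)=\sum_{|v|_1=m}\binom m{v_1,\dots,v_d}z_1^{v_1}\cdots z_d^{v_d}\,c_\alpha(v)\qquad(|z|_1=1),$$

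all entries of all the vectors $c_0(v)$ are positive. The vectors $c_\alpha(v)$ are affine in $\alpha$, with rational coefficients. Their coordinates sum to $1$, by uniqueness of the expansion.

Given $e$, compute a rational $\alpha>0$ so small that all entries of the $c_\alpha(v)$ are positive and $\epsilon\|DF_\alpha\|\le\frac14$ on the simplex. Let $L$ be a common denominator of these entries, and put

$$R^e(v)=L\,c_\alpha(v).$$

This is a balanced rule with positive integer entries. The process $X_n/L$ has mean field $\epsilon F_\alpha$.

The map $z\mapsto z+\epsilon F_\alpha(z)$ fixes $\theta$, is a local diffeomorphism there, and sends the simplex into $\Delta_{R^e}$. So $\Delta_{R^e}$ contains a neighbourhood of $\theta$ in the hyperplane. The rule is irreducible, and Corollary 8 applies with $b_0=\frac14$.

By Step 2, alternative 1 of Theorem C holds if $D_e$ has no integer zero, and alternative 2 holds if it has one. ∎

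## 8. The threshold $1/2$ is sharp

We use the figure-eight attractor, a standard example of Lyapunov irregularity [15]. Fix $c>\frac12$ and $0<u<c-\frac12$. Take a smooth, compactly supported planar field equal to $(ux_1,-cx_2)$ on $[-1,1]^2$, such that each unstable half-axis returns as a stable half-axis. Let $\Lambda$ be the resulting figure eight. Let the $\xi_n$ be independent standard Gaussian vectors, and let $r_n=0$.

An orbit that enters the square at a small distance $s$ from the stable axis stays there for a time $u^{-1}\log(1/s)$. It next enters at a distance comparable to $s^{c/u}$. So $\Lambda$ is an attractor. Every orbit attracted to $\Lambda$ either converges to $0$ or has entrance times satisfying $T_{j+1}/T_j\to c/u$.

Choose $\rho$ with $1+\frac1{2u}<\rho<\frac cu$. Then every orbit path attracted to $\Lambda$ belongs to the $0$-event

$$\mathcal A=\Big\{x:\ \liminf_{k\to\infty}\ \max_{n_k\le n\le e^{\rho k}}|x_n|=0\Big\}.$$

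While $X$ stays in the square, its first coordinate follows a linear Gaussian recursion. Run from time $n_k$ to time $e^{\rho k}$, that recursion has conditional standard deviation comparable to $e^{(u(\rho-1)-1/2)k}$, which grows exponentially. So the probability of staying in the square throughout this period is exponentially small. By Borel–Cantelli, $\mathbb P(X\in\mathcal A)=0$.

However, $X$ is attracted to $\Lambda$ with positive probability, because $\Lambda$ is an attainable attractor [2, Theorem 7.3]. On that event, $X$ is almost surely asymptotic to no orbit. The event of attraction outside $\mathcal A$ has positive probability and contains no orbit. The event of attraction within $\mathcal A$ has positive Lebesgue measure and probability zero. So all three conclusions of Theorem 1 fail for paths attracted to $\Lambda$.

Each orbit in $\Lambda$ spends a bounded time outside the square, so $\|Df^{-k}\|\le Ce^{ck}$ on $\Lambda$. By Lemma 2(ii), the paths just considered have a gap at every $b>c$. Since $c$ can be arbitrarily close to $\frac12$, the threshold in the definition of tameness cannot be raised.
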